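\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\mathrm{d}}
\newcommand\cA{\mathcal{A}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Water waves beyond the KdV time scale]{Sobolev bounds and strong convergence for periodic water waves beyond the Korteweg--de Vries time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that periodic gravity water waves in the Korteweg--de Vries regime exist for times longer than any inverse power of the shallowness parameter, for almost every smooth initial profile drawn from a Gaussian measure of arbitrary size. During all this time they converge, in every Sobolev norm, to an invariant torus of two KdV equations. The proof couples modified energies for the low frequencies with a control of the growth of the high frequencies which is uniform in the depth.
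\end{abstract}

\maketitle

\section{Introduction}

We study the two-dimensional gravity water wave system
\begin{equation}\label{WW}\tag{WW}
\partial_t\zeta=G(\zeta)\psi,\qquad
\partial_t\psi=-\zeta-\frac\eps2\psi_x^2+\frac{\eps^2}{2}\,\frac{(G(\zeta)\psi+\eps\zeta_x\psi_x)^2}{1+\eps^3\zeta_x^2},
\end{equation}
where $\zeta,\psi:\R\times\T\to\R$, $\T=\R/\Z$, and $\zeta$ has zero mean. Here $h>0$ is the ratio of the depth to the wavelength and $\eps=h^2$. The Dirichlet--Neumann operator is
\begin{equation}\label{DN}
G(\zeta)\psi=-\partial_x\int_{-1}^{\eps\zeta}\Phi_x\,\dd z,
\end{equation}
where $\eps\Phi_{xx}+\Phi_{zz}=0$ in $\{-1<z<\eps\zeta(x)\}$, with $\Phi=\psi$ at the surface and $\Phi_z=0$ at the bottom. There is no surface tension.

This scaling is the \textit{KdV regime}, in which dispersion and nonlinearity have the same strength, as they do in cnoidal and solitary waves. For small $h$ a solution splits into two counter-propagating waves, whose profiles evolve on the time scale $h^{-2}$ according to
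\begin{equation}\label{KdV}\tag{KdV}
\partial_tq=K(q):=-q_{xxx}+6qq_x.
\end{equation}
Existence and approximation on this time scale go back to Craig \cite{Cr}, Schneider and Wayne \cite{SW}, and Alvarez-Samaniego and Lannes \cite{AL}; see also \cite{La13}. Solutions of \eqref{KdV} are bounded for all times in every Sobolev norm, so one expects water waves to live much longer. Bambusi \cite{Ba} showed that the next order of the normal form is still integrable, but to our knowledge no power of $h^{-1}$ has been gained on the lifespan of general periodic solutions. A similar difficulty arises for the Fermi--Pasta--Ulam chain \cite{BM,GPR}, where however existence is not an issue.

Long lifespans are known when the depth is fixed and the amplitude tends to zero. We mention \cite{HIT,BFP} for gravity waves, the almost global results \cite{BD,BMM}, which require surface tension, and the quasi-periodic solutions of \cite{BBHM}. These works perturb the linear flow, which is not possible in the KdV regime. For large solutions of \eqref{KdV} itself, Huang \cite{Hu} recently proved long-time stability of the actions near finite-gap tori under analytic Hamiltonian perturbations. System \eqref{WW} is a singular perturbation of \eqref{KdV}: each order of its expansion loses two more derivatives, and above the frequency $h^{-1}$ it is a quasilinear system whose dispersion is weaker than its transport.

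Here we prove that for almost every smooth profile, with no smallness assumption, the lifespan exceeds $h^{-r}$ for every $r$.

Our starting point is the strategy of Chauleur \cite{Ch} for another singular limit, the continuum limit of the discrete nonlinear Schr\"odinger equation. There, \textit{modified energies} in the spirit of \cite{PTV} control high Sobolev norms uniformly in the small parameter. This control replaces the missing conservation laws, and pays for the error made when a band-limited version of the solution is inserted in the limit equation. The final Gronwall argument of \cite{Ch} would only gain a logarithm for \eqref{WW}. We replace it by modified energies built on the KdV actions, and we couple the two steps. The growth of the high frequencies is driven by the stretching of the free surface, and this stretching is itself bounded by a modified energy of the low frequencies.

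Section~\ref{s:results} contains the notations and the statements. In Section~\ref{s:DN} we collect properties of \eqref{WW} which are uniform in $h$. The high frequencies are estimated in Section~\ref{s:high}. Theorems~\ref{th:bound} and~\ref{th:conv} are proved in Section~\ref{s:conv}, and Theorem~\ref{th:generic} in Section~\ref{s:generic}. The results that we borrow are stated in Appendix~\ref{s:app}.

\section{Functional context and main results}\label{s:results}

\subsection{Riemann variables}
We identify $\psi$ modulo constants and use the unknown
\[ w=(u,v),\qquad u=-\tfrac34(\zeta+\psi_x),\quad v=-\tfrac34(\zeta-\psi_x), \]
which has zero mean. We write \eqref{WW} as $\partial_tw=\cX(w)$. The field $\cX$ commutes with translations and is \textit{reversible}: $\cX\circ\rho=-\rho\cX$, where $\rho w(x)=w(-x)$. We denote by $H^m$ the Sobolev spaces on $\T$, restricted to zero mean when they refer to $w$ or to a KdV potential. The sharp projections on the modes $e^{2\pi ikx}$ with $|k|\le\lambda$ and $|k|>\lambda$ are $P_{\le\lambda}$ and $P_{>\lambda}$.

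\subsection{Invariant tori of KdV}
Let $I_n(q)$ and $\omega_n(q)$, $n\ge1$, be the actions and frequencies of \eqref{KdV} (see Appendix~\ref{s:app}). A smooth profile $w_0=(u_0,v_0)$ lies on the torus
\[ \cT=\{(u,v)\ :\ I_n(u)=I_n(u_0),\ I_n(v)=I_n(v_0)\text{ for all }n\}, \]
which is compact in every $H^m$. We write $d_m(w)$ for the distance from $w$ to $\cT$ in $H^m$. For a finitely supported sequence of integers $l$ we set $W(l)=\prod_n(1+n^2l_n^2)$, so that $\sum_lW(l)^{-1}<\infty$. We call $w_0$ \textit{nonresonant} if there are $c,\tau>0$ such that
\begin{equation}\label{dioph}
|l\cdot\omega(u_0)+l'\cdot\omega(v_0)|\ge c\,(W(l)W(l'))^{-\tau}\qquad\text{for all }(l,l')\ne0.
\end{equation}
Conditions of this form were introduced by Bourgain \cite{Bo05}.

\subsection{Main results}

\begin{theorem}\label{th:bound}
Let $w_0$ be smooth and nonresonant, and let $r,m\in\N^*$. There are $h_0,C>0$ such that for $0<h\le h_0$, system \eqref{WW} has a unique smooth solution on $[-h^{-r},h^{-r}]$ with $w(0)=w_0$, and
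\[ \|w(t)\|_{H^m}\le C\qquad\text{for }|t|\le h^{-r}. \]
\end{theorem}

\begin{theorem}\label{th:conv}
In the setting of Theorem~\ref{th:bound}, we also have for $|t|\le h^{-r}$
\[ d_m(w(t))\le Ch,\qquad \sum_{n\ge1}n^{2m+1}\big(|I_n(u(t))-I_n(u_0)|+|I_n(v(t))-I_n(v_0)|\big)\le Ch^2. \]
\end{theorem}

\begin{theorem}\label{th:generic}
Let $\mathsf A>0$ be arbitrary, and let $u_0,v_0$ be independent copies of
\begin{equation}\label{gauss}
q(x)=\mathsf A\sum_{n\ge1}n^{-1}e^{-\sqrt n}\,(g_n\cos2\pi nx+g_n'\sin2\pi nx),
\end{equation}
where the $g_n,g_n'$ are independent standard Gaussians. Then $w_0$ is almost surely smooth and nonresonant.
\end{theorem}

Let us comment on these statements.
\begin{itemize}
\item Condition \eqref{dioph} does not involve $h$, so no small value of the depth is excluded. By Theorem~\ref{th:generic}, nonresonant profiles are dense in every $H^m$.
\item Theorem~\ref{th:conv} gives convergence to a torus and not to a single KdV trajectory, since the higher order terms shift the frequencies.
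\item We make no claim for resonant profiles, such as standing waves, and the constants are not uniform in $w_0$. Global existence at fixed $h$ remains open.
\end{itemize}

In what follows $h$ is small, and the constants $c,C>0$ never depend on it.

\section{The Dirichlet--Neumann operator}\label{s:DN}

We have $G(0)=\Omega^2$, where $\Omega$ is the Fourier multiplier with symbol $\Omega_k=(2\pi|k|\tanh(2\pi h|k|)/h)^{1/2}$. As $\Omega_k$ increases and $\Omega_k/|k|$ decreases with $|k|$, we have for $k,k'\ne0$
\begin{equation}\label{Omega}
c|k|^{1/2}\le\Omega_k\le C\min\big(|k|,(|k|/h)^{1/2}\big),\qquad \Omega_{k'}\le C\langle k-k'\rangle\Omega_k.
\end{equation}

\subsection{Uniform analyticity}
We flatten the domain as usual, allowing for a change of horizontal variable.

\begin{lemma}\label{l:flat}
Let $x=\chi(\alpha)$ be a diffeomorphism of $\T$ with $\chi_\alpha=1+\eps\vartheta$, and $\tilde\zeta=\zeta\circ\chi$. Then
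\[ \chi_\alpha\,(G(\zeta)\phi)\circ\chi=\Omega\big(1+\eps\mathsf N(\vartheta,\tilde\zeta)\big)\Omega(\phi\circ\chi). \]
The operator $\mathsf N$ is self-adjoint for real arguments and equivariant under translations. For $n\ge1$, it is a bounded holomorphic map from any ball of $H^{n+1}\times H^{n+1}$ to $\mathcal B(L^2)\cap\mathcal B(H^n)$, uniformly for small $h$.
\end{lemma}
\begin{proof}
Set $z=z'+\eps(1+z')\tilde\zeta(\alpha)$ and $p=(\partial_\alpha\Phi,h^{-1}\partial_{z'}\Phi)$. The form $\langle G\phi,\phi\rangle=\iint\Phi_x^2+\eps^{-1}\Phi_z^2$ becomes
\[ \iint_{\T\times(-1,0)}\frac{1+\eps\tilde\zeta}{1+\eps\vartheta}\Big(p_1-\frac{\eps h(1+z')\tilde\zeta_\alpha}{1+\eps\tilde\zeta}\,p_2\Big)^2+\frac{1+\eps\vartheta}{1+\eps\tilde\zeta}\,p_2^2=\langle(1+\eps\mathsf M)p,p\rangle. \]
The symmetric matrix $\mathsf M$ is holomorphic in $(\vartheta,\tilde\zeta)$, and uniformly bounded as a multiplier on $L^2$ and on $L^2_{z'}H^n$. Let $\Pi$ be the orthogonal projection on the scaled gradients of functions vanishing at $z'=0$. The scaled gradient of the flat harmonic extension of $\tilde\phi=\phi\circ\chi$ is $\mathsf E\Omega\tilde\phi$, where $\mathsf E$ is an isometry and $\Pi\mathsf E=0$. Both $\Pi$ and $\mathsf E$ commute with translations, so they have norm one at each Sobolev level in $\alpha$. The elliptic problem reads $p-\mathsf E\Omega\tilde\phi\in\operatorname{ran}\Pi$ and $\Pi(1+\eps\mathsf M)p=0$. Hence $p=(1+\eps\Pi\mathsf M)^{-1}\mathsf E\Omega\tilde\phi$ and
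\[ \mathsf N=\mathsf E^*\mathsf M(1+\eps\Pi\mathsf M)^{-1}\mathsf E, \]
where the inverse is a Neumann series.
\end{proof}

We introduce the surface velocities and the Taylor coefficient
\[ B=\frac{G\psi+\eps\zeta_x\psi_x}{1+\eps^3\zeta_x^2},\qquad V=\psi_x-\eps^2\zeta_xB,\qquad \mathfrak a=1+\eps^2(\partial_tB+\eps VB_x), \]
as well as $X_0w=(-u_x,v_x)$, whose flow is $1$-periodic. We apply Lemma~\ref{l:flat} with $\chi=\mathrm{id}$ and use $|\Omega_k^2-(2\pi k)^2|\le C\eps k^4$. This shows that
\begin{equation}\label{regular}
\eps^{-1}(\cX-X_0),\qquad V,\qquad B,\qquad \eps^{-1}(V_x+B)
\end{equation}
are bounded holomorphic maps from any ball of $H^{n+3}$ to $H^n$, uniformly for small $h$. The same holds for $\eps^{-2}(\mathfrak a-1)$ from $H^{n+6}$ to $H^n$.

\subsection{Long wave expansion}
For a function $F$ and a vector field $X$ we define the averages
\[ \overline F=\int_0^1F\circ e^{tX_0}\,\dd t,\qquad \overline X=\int_0^1e^{-tX_0}X\circ e^{tX_0}\,\dd t. \]

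\begin{lemma}\label{l:exp}
Let $R\in\N^*$. There are $\nu_0\in\N$ and differential polynomials $X^\eps=\sum_{i\le R}\eps^iX_i$ and $V^\eps=\sum_{i\le R}\eps^iV_i$, of order at most $\nu_0-1$, such that for every $n$
\[ \|\cX(w)-X^\eps(w)\|_{H^n}+\|V(w)-V^\eps(w)\|_{H^n}\le C\eps^{R+1} \]
on bounded sets of $H^{n+\nu_0}$. The $X_i$ are reversible, the $V_i$ commute with $\rho$, $V_0=\psi_x$, and
\[ \overline{X_1}=Z:=\tfrac16\big(K(u),-K(v)\big). \]
\end{lemma}
\begin{proof}
This is the classical shallow water expansion \cite{Cr,La13}. The function
\[ \Phi^{\rm app}=\sum_{i\le R+1}\frac{(-\eps)^i(1+z)^{2i}}{(2i)!}\,\partial_x^{2i}f \]
satisfies the bottom condition and $\Phi^{\rm app}_{xx}+\eps^{-1}\Phi^{\rm app}_{zz}=O(\eps^{R+1})$. We choose recursively $f=\psi+\frac\eps2\psi_{xx}+\cdots$, with corrections polynomial in the derivatives of $\zeta$ and $\psi_x$, so that the trace of $\Phi^{\rm app}$ is $\psi+O(\eps^{R+1})$. By the Poincar\'e inequality and the Neumann series of Lemma~\ref{l:flat}, the scaled gradient of $\Phi-\Phi^{\rm app}$ is $O(\eps^{R+1})$ in $L^2_{z'}H^{n+2}$, with a loss of derivatives depending only on $R$. Then \eqref{DN} gives the expansions, which inherit the symmetries of $\cX$ and $V$. In particular $G\psi=-\psi_{xx}-\eps\partial_x(\zeta\psi_x+\frac13\psi_{xxx})+O(\eps^2)$. The two components of $X_1$ are therefore
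\[ \partial_x\Big(\tfrac13(u^2-v^2)-\tfrac16(u-v)_{xx}\pm\tfrac16(u-v)^2\Big), \]
and their average is $Z$ because $u$ and $v$ have zero mean.
\end{proof}

\subsection{The linearized flow}\label{s:lin}
Let $w$ be a solution and let $y$, with components $(\dot\zeta,\dot\psi)$, solve $\partial_ty=\dd\cX(w)y$. By Lemma~\ref{l:lannes}, the good unknowns $\eta=\dot\zeta$ and $\phi=\dot\psi-\eps^2B\dot\zeta$ solve \eqref{linearized}. We remove the transport terms with the Lagrangian map
\[ \partial_t\chi=\eps V(t,\chi),\qquad \chi(0,\alpha)=\alpha,\qquad \chi_\alpha=1+\eps\vartheta. \]
The functions $\tilde\eta=\chi_\alpha\,\eta\circ\chi$ and $\tilde\phi=\phi\circ\chi$ satisfy
\[ \partial_t\tilde\eta=\Omega(1+\eps\mathsf N)\Omega\tilde\phi,\qquad \partial_t\tilde\phi=-(1+\eps b)\tilde\eta,\qquad 1+\eps b:=(\mathfrak a\circ\chi)/\chi_\alpha. \]
Working on the nonzero Fourier modes, we set
\[ Y=\cG(t)y:=\big(\Omega^{-1/2}\tilde\eta-i\Omega^{1/2}\tilde\phi,\ \Omega^{-1/2}\tilde\eta+i\Omega^{1/2}\tilde\phi\big). \]
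We obtain $(\partial_t-i\cL)\cG=\cG(\partial_t-\dd\cX(w))$, where
\begin{equation}\label{L}
\cL=\sigma\big(\Omega+\eps\Omega^{1/2}Q\Omega^{1/2}\big),\qquad
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Q=\frac12\begin{pmatrix}b+\mathsf N&b-\mathsf N\\b-\mathsf N&b+\mathsf N\end{pmatrix}.
\end{equation}
Note that $\sigma\cL$ is symmetric.

\section{Bounds on the growth of high frequencies}\label{s:high}

For a solution on $[0,T]$ we set
\[ \Theta(\lambda)=\sup_{0\le t\le T}\|P_{>\lambda}w(t)\|_{H^5}. \]
The aim of this section is the following estimate, which does not use \eqref{dioph}.

\begin{proposition}\label{p:tail}
Let $r,n\in\N^*$ and $0<a\le\frac14$, and set $\Lambda=h^{-a}$, $\lambda_*=h^{-4r}$. There is $s_1=s_1(r,n,a)$ with the following property. Let $w_0$ be smooth, let $A,M>0$, and let $w$ solve \eqref{WW} on $[0,T]$, $T\le h^{-r}$, with $w(0)=w_0$ and
\[ \|w(t)\|_{H^{s_1}}\le A,\qquad\|\vartheta(t)\|_{C^{s_1}}\le A. \]
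If $h\le h_0(r,n,a,w_0,A,M)$, then for $\lambda=\Lambda$ and for all $\lambda\ge\lambda_*$,
\begin{equation}\label{tail}
\Theta(\lambda)\le\lambda^{-n}\,\Theta(\lambda/\log^4\lambda)+\lambda^{-M}.
\end{equation}
\end{proposition}

Short waves riding on long ones exchange energy with them, but their \textit{wave action} $\|Y\|_{L^2}^2$ is an adiabatic invariant. We show that almost no action crosses the frequency $\Lambda$, where the KdV dispersion is effective, and that almost none moves between dyadic blocks above $\lambda_*$. We do not need to know how it is distributed in between.

In this section $N$ denotes an integer which can be made as large as we wish by increasing $s_1$, and which may decrease from line to line. We fix $\lambda\ge\Lambda$ and write $\Theta_*=\Theta(\lambda/\log^4\lambda)$. A quantity is \textit{negligible} if it is bounded on $[0,T]$ by $C\lambda^{-N}\Theta_*+C_M\lambda^{-M}$ for every $M$. This property survives multiplication by fixed powers of $\lambda$, hence by $T$ or $\lambda_*$. We have to prove that $\Theta(\lambda)$ is negligible.

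\subsection{Reduction to a linear equation}
The maps $\cG^{\pm1}$ are made of Fourier multipliers, multiplications and compositions with $\chi^{\pm1}$, and they lose at most two derivatives. As $\chi_\alpha=1+O(\eps)$, integrations by parts show that their matrices in the Fourier basis satisfy
\begin{equation}\label{Gloc}
|(\cG^{\pm1})_{kk'}|\le C\max(|k|,|k'|)^{-N}\qquad\text{if }|k|/|k'|\notin(\tfrac12,2).
\end{equation}

\begin{lemma}\label{l:reduc}
Let $\mu=\lambda/\log^2\lambda$, $y=P_{>\mu}w$ and $Y=\cG y$. Then $\partial_tY=i\cL Y+f$ and $\|Y\|_{H^1}\le C\Theta_*$. Moreover $\|Y(0)\|_{L^2}$, $\lambda^{-N}\|f\|_{L^2}$ and $\|P_{>\lambda/50}f\|_{L^2}$ are negligible.
\end{lemma}
\begin{proof}
The bounds on $Y$ follow from the definition of $\Theta$ and the smoothness of $w_0$. By Taylor's formula, $f=\cG f_0$ with
\[ f_0=P_{>\mu}\cX(P_{\le\mu}w)-P_{\le\mu}\dd\cX(w)y+O_{H^2}(\Theta_*^2). \]
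The last term is negligible since $\Theta_*\le C\lambda^{6-s_1}$. Let $\cX_p$ be the Taylor polynomial at $0$ of $\cX:H^5\to H^2$, of degree $p=\lfloor\frac1{100}\log^2\lambda\rfloor$. By Cauchy's estimates on a larger ball, $\cX_p$ is Lipschitz uniformly in $p$, and $\cX-\cX_p=O(2^{-p})$ is negligible. As $\cX_p$ commutes with translations, it multiplies the degree of a trigonometric polynomial by at most $p$. Hence
\[ P_{>\mu}\cX_p(P_{\le\mu}w)=P_{>\mu}\big(\cX_p(P_{\le\mu}w)-\cX_p(P_{\le\mu/p}w)\big) \]
is $O(\Theta_*)$ and has frequencies at most $\lambda/100$. The same is true of $P_{\le\mu}\dd\cX(w)y$, and we conclude by \eqref{Gloc}.
\end{proof}

\subsection{Time regularity of the coefficients}
Let $\delta g(t)=g(t+1)-g(t)$. The next lemma says that $Q$ is a slow modulation of a periodic function of time.

\begin{lemma}\label{l:slow}
The operator $Q$ has a self-adjoint extension to $[0,T+N]$ such that, wherever the left-hand side is defined,
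\[ |\partial_t^l\delta^iQ_{kk'}|\le C\eps^i\langle k-k'\rangle^{-N},\qquad 0\le l,i\le N. \]
\end{lemma}
\begin{proof}
We call a map \textit{admissible} if, for every $p$, it is $C^p$ from some $H^{p'}$ to $H^p$, with bounds uniform in $h$. Let $g=(w,\chi-\mathrm{id},\vartheta+\zeta\circ\chi)$. Since
\[ \partial_t(\vartheta+\zeta\circ\chi)=(V_x+B)\circ\chi+\eps\vartheta\,V_x\circ\chi, \]
we get from \eqref{regular} that $\partial_tg=X_0g+\eps F(g)$, where $X_0$ acts on the first component only and $F$ is admissible. The mean of $\chi-\mathrm{id}$ may be large, but all our maps are periodic with respect to it.

We continue $g$ after $T$ by the Picard iterate of order $N+1$ of the Duhamel formula issued from $g(T)$. The extended function solves the equation up to an error which vanishes to order $N+1$ at $T$, and which is $O(\eps^{N+1})$ together with its first $N$ time derivatives. As $e^{X_0}=1$,
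\begin{equation}\label{delta}
\delta g(t)=\eps\int_0^1e^{(1-t')X_0}F(g(t+t'))\,\dd t'+O(\eps^{N+1}).
\end{equation}
Suppose that $\delta^jg=O(\eps^j)$ for $1\le j\le i$. The Newton polynomial $\pi(\theta)=\sum_{j\le i}\binom\theta j\delta^jg(t)$ interpolates $g(t+\theta)$ at $\theta=0,\dots,i$, and $\pi^{(j)}=O(\eps^j)$ on $[0,i]$ for $j\ge1$. For any admissible $F'$, the difference $\delta^i(F'(g))(t)$ is an average of $(F'\circ\pi)^{(i)}$, so it is $O(\eps^i)$. By \eqref{delta} and induction, this holds for all $i\le N$, at the cost of finitely many derivatives.

Finally, $Q$ and its iterated commutators with $\partial_\alpha$ are admissible functions of $g$ with values in $\mathcal B(L^2)$, because equivariance gives $[\partial_\alpha,\mathsf N]=\dd\mathsf N[\vartheta_\alpha,\tilde\zeta_\alpha]$. By the equation, so are their time derivatives, up to $O(\eps^{N+1})$.
\end{proof}

\subsection{Very high frequencies}
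We prove \eqref{tail} for $\lambda\ge\lambda_*$, using the corrector of the adiabatic theorem \cite{Ka}. Let $\cL_\lambda$ be the compression of $\cL$ to the window $\lambda/8\le|k|\le16\lambda$. On this window $\cL_\lambda/\Omega_\lambda=\sigma\Omega/\Omega_\lambda+O(\eps)$, with two bounded time derivatives, and the spectrum of $\sigma\Omega/\Omega_\lambda$ lies in $\pm[\frac18,16]$. Let $\gamma$ be the dilate by $\Omega_\lambda$ of a fixed contour enclosing only the positive interval, and let $\mathcal P$ be the corresponding Riesz projection of $\cL_\lambda$. We set
\[ S=2\mathcal P-1=\sigma+O(\eps),\qquad S_1=-\frac1{2\pi}\oint_\gamma(z-\cL_\lambda)^{-1}[\mathcal P,\partial_tS](z-\cL_\lambda)^{-1}\dd z. \]
Then $i[\cL_\lambda,S_1]=[\mathcal P,[\mathcal P,\partial_tS]]=\partial_tS$, and $\|S_1\|+\|\partial_tS_1\|\le C/\Omega_\lambda\le C\lambda^{-1/2}$. The modified energy
\[ \mathcal E_\lambda(U)=\operatorname{Re}\langle\sigma(S+S_1)U,U\rangle \]
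is thus equivalent to $\|U\|_{L^2}^2$. If $\partial_tU=i\cL_\lambda U$, its derivative is $\operatorname{Re}\langle\sigma(\partial_tS_1)U,U\rangle$, because $\sigma\cL_\lambda$ is self-adjoint. Since $T\le\lambda^{1/4}$, the propagator of $i\cL_\lambda$ is bounded on $[0,T]$.

Let $\theta_0,\theta_1,\dots$ be smooth functions of $|k|/\lambda$, supported in the window and equal to $1$ on $\lambda/2\le|k|\le4\lambda$, with $\theta_{j-1}=1$ near the support of $\theta_j$. By Lemma~\ref{l:slow} and \eqref{Omega},
\[ \|[\theta_j,\cL]Y\|_{L^2}\le C\frac{\eps\Omega_\lambda}{\lambda}\|\theta_{j-1}Y\|_{L^2}+C\lambda^{-N}\|Y\|_{L^2},\qquad \frac{\eps\Omega_\lambda}{\lambda}\le C\lambda^{-1/2}. \]
Duhamel's formula and Lemma~\ref{l:reduc} give
\[ \sup_t\|\theta_jY\|_{L^2}\le C\lambda^{-1/4}\sup_t\|\theta_{j-1}Y\|_{L^2}+\text{negligible}. \]
After $4N$ steps we find that the part of $Y$ in $\lambda/2\le|k|\le4\lambda$ is negligible. By \eqref{Gloc}, so is the $H^5$ norm of $P_{\le2\lambda}P_{>\lambda}w$. Summing these bounds over the frequencies $2^j\lambda$ proves \eqref{tail} for $\lambda\ge\lambda_*$.

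\subsection{Intermediate frequencies}
We now take $\lambda=\Lambda$. The modified energy comes from a normal form of the kind used for linear Schr\"odinger equations in \cite{BGMR}, see also \cite{Bo99}. Here the spectral gap is only of size $\eps\Lambda^2$, and it is measured modulo $2\pi$.

We split the indices $(k,\pm)$ into three blocks: $|k|\le\Lambda/8$, then $|k|>\Lambda/8$ with the sign $+$, and $|k|>\Lambda/8$ with the sign $-$. For $p\in\{0,1\}$, let $\cM^p(\kappa)$ be the class of time-dependent matrices with
\[ |\partial_t^l\delta^i\Gamma_{kk'}|\le C\kappa\,\eps^i\,\Omega_k^p\,\langle k-k'\rangle^{-N},\qquad 0\le l,i\le N. \]
By the Leibniz rules, $\cM^0(1)$ is a Banach algebra. By \eqref{Omega}, the product in either order of $\cM^0(\kappa)$ and $\cM^1(\kappa')$ lies in $\cM^1(\kappa\kappa')$. Suppose that
\begin{equation}\label{step}
\cL=\sigma\Omega+\mathcal D+\cR,\qquad \mathcal D\in\cM^1(\eps)\text{ block diagonal},\qquad \cR\in\cM^1(\eps\kappa)\text{ off-diagonal},
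\end{equation}
with $\kappa\le1$ and $\sigma\cL$ symmetric. By Lemma~\ref{l:slow}, this holds with $\kappa=1$. We look for $\Gamma\in\cM^0(\kappa/\Lambda)$ such that
\begin{equation}\label{homol}
\partial_t\Gamma-i[\sigma\Omega,\Gamma]-i\cR\in\cM^1(\eps\kappa/\Lambda).
\end{equation}
We work entry by entry, and write $\varpi$ for the difference of the two corresponding eigenvalues of $\sigma\Omega$.
\begin{itemize}
\item If $|k-k'|>\Lambda/16$, we take $\Gamma=0$ and use the off-diagonal decay of $\cR$.
\item If $|k-k'|\le\Lambda/16$ and the signs differ, then $|\varpi|\ge\Omega_k\ge c\Lambda$. We take $\Gamma=-\cR/\varpi$, which is of size $\eps\kappa\le\kappa/\Lambda$. The error in \eqref{homol} is $\partial_t\Gamma$.
\item If $|k-k'|\le\Lambda/16$ and the signs agree, then $|k|$ and $|k'|$ lie in $[\Lambda/16,\Lambda/4]$, on different sides of $\Lambda/8$. On this range the derivative of $k\mapsto2\pi k-\Omega_k$ is comparable to $\eps\Lambda^2$, and $\eps\Lambda^3=o(1)$. Hence $|1-e^{i\varpi}|\ge c\eps\Lambda^2$. We take
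\[ \Gamma(t)=\frac{i}{1-e^{i\varpi}}\int_0^1e^{i\varpi(1-t')}\cR(t+t')\,\dd t', \]
which is of size $\eps\kappa\Lambda/(\eps\Lambda^2)=\kappa/\Lambda$. The error in \eqref{homol} is $i\,\delta\cR/(1-e^{i\varpi})$, which gains $\Lambda^{-2}$ on $\cR$.
\end{itemize}
These formulas make $\sigma\Gamma$ skew-adjoint. The unknown $e^{-\Gamma}Y$ evolves with the generator
\[ i\sigma\Omega+ie^{-\Gamma}(\mathcal D+\cR)e^{\Gamma}-\int_0^1e^{-\theta\Gamma}\big(\partial_t\Gamma-i[\sigma\Omega,\Gamma]\big)e^{\theta\Gamma}\,\dd\theta. \]
By \eqref{homol}, this is $i$ times an operator of the form \eqref{step}, with the same symmetry and with $\kappa/\Lambda$ instead of $\kappa$. One unit of the extended time interval has been used.

Iterating, we get $\mathcal U$ with $\mathcal U^{\pm1}\in\cM^0(1)$ which achieves $\kappa=\Lambda^{-N}$ on $[0,T]$. On each of the two high blocks $\sigma$ is constant, so $\sigma\Omega+\mathcal D$ is symmetric there. Therefore
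\[ \frac{\dd}{\dd t}\|P_{>\Lambda/8}\,\mathcal UY\|_{L^2}\le C\Lambda^{-N}\|Y\|_{H^1}+\|P_{>\Lambda/8}\,\mathcal Uf\|_{L^2}. \]
By Lemma~\ref{l:reduc} and the off-diagonal decay of $\mathcal U^{\pm1}$, the right-hand side is negligible, and then so is $\|P_{>\Lambda/2}Y\|_{L^2}$. Finally, \eqref{Gloc} gives
\[ \Theta(\Lambda)\le C\lambda_*^7\sup_t\|P_{>\Lambda/2}Y\|_{L^2}+C\Lambda^{-N}\Theta_*+\Theta(\lambda_*). \]
The last term is negligible by the previous subsection. This proves Proposition~\ref{p:tail}.\qed

\section{Strong convergence in Sobolev spaces}\label{s:conv}

From now on $w_0$ is smooth and nonresonant.

\subsection{Modified energies near the torus}
Let $\cA_m$ be the set of bounded holomorphic functions, with values in a given Banach space, on some complex neighborhood of $\cT$ in $H^m$. We write $XF=\dd F[X]$. We say that $F$ is even or odd when $F\circ\rho=F$ or $F\circ\rho=-F$. A reversible field maps even functions to odd ones. As in \cite{BD}, it is this symmetry which removes the secular terms.

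In Birkhoff coordinates, $Z$ rotates each mode with the frequencies $\varpi(w)=\frac16(\omega(u),-\omega(v))$, and $X_0$ rotates them with constant frequencies. Let $Z_0$ be the field with the frozen frequencies $\varpi(w_0)$.

\begin{lemma}\label{l:homol}
Let $F\in\cA_m$ be odd, with $\overline F=F$, and vanish to order $k\ge0$ on $\cT$. Let $\nu_1\ge2\tau+2$ be an integer. There is an even $\varphi\in\cA_{m+\nu_1}$, vanishing to order $k$ on $\cT$, such that $X_0\varphi=0$ and $Z_0\varphi=F$. Moreover $(Z-Z_0)\varphi$ vanishes to order $k+1$ on $\cT$.
\end{lemma}
\begin{proof}
We let $n$ run over the modes of both components. Let $\mathsf R_\theta$ be the rotation by the angles $\theta=(\theta_n)$, and set $F_l=\int F\circ\mathsf R_\theta\,e^{-il\cdot\theta}\dd\theta$, with the Haar measure. The reflection $\rho$ preserves the actions and reverses the Poisson bracket. It thus preserves each real torus, and $\rho\mathsf R_\theta=\mathsf R_{-\theta}\rho$. Hence $F_0=0$ and $F_l\circ\rho=-F_{-l}$.

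If $e^{|\operatorname{Im}\theta_n|}\le1+\beta n^{\nu_1}$ for all $n$, then $\mathsf R_\theta-\mathsf R_{\operatorname{Re}\theta}$ has norm at most $\beta$ from the level $m+\nu_1$ to the level $m$. For a small fixed $\beta$ we can therefore shift the contours of integration. On a neighborhood of $\cT$ in $H^{m+\nu_1}$, this yields
\[ \|F_l\|\le C\prod_n(1+\beta n^{\nu_1})^{-|l_n|}. \]
Since $\sum_{j\ne0}(1+n^2j^2)^\tau(1+\beta n^{\nu_1})^{-|j|}=O(n^{-2})$, condition \eqref{dioph} shows that
\[ \varphi=\sum_{l\ne0}\frac{F_l}{i\,l\cdot\varpi(w_0)} \]
converges normally. It has the stated properties because rotations preserve $\cT$ and commute with $e^{tX_0}$. Finally $(Z-Z_0)\varphi=(\varpi-\varpi(w_0))\cdot\partial_\theta\varphi$. The first factor is holomorphic with values in $\ell^2$ by Lemma~\ref{l:birk}, and vanishes on $\cT$. The second is holomorphic as a bounded operator on $\ell^2$, and vanishes to order $k$.
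\end{proof}

\begin{proposition}\label{p:cohom}
Let $X'=X_0+\sum_{i\ge1}\eps^iX_i'$ be a finite sum of reversible polynomial fields, continuous from $H^{m+\nu_0}$ to $H^m$ for all $m\ge1$, with $\overline{X_1'}=Z$. There is $\nu=\nu(R,\nu_0,\tau)$, independent of $m$, with the following property. For every finite sum $F=\sum_{i\ge1}\eps^iF_i$ of odd functions $F_i\in\cA_{m+\nu_0}$ with $\overline{F_1}=0$, there is a finite sum $\varphi=\sum_{i\ge1}\eps^i\varphi_i$, with $\varphi_i\in\cA_{m+\nu}$, such that
\[ \|X'\varphi(w)-F(w)\|\le Ch^R\qquad\text{whenever }d_{m+\nu}(w)\le h^{1/4}. \]
\end{proposition}
\begin{proof}
We give the weight $3i+k$ to a term $\eps^iE$, where $E$ is odd and vanishes to order $k$ on $\cT$. At distance $h^{1/4}$ from $\cT$ such a term is $O(h^{(3i+k)/4})$. We use two operations.

(a) If $\overline E=0$, the function $\varphi'=\int_0^1t\,E\circ e^{tX_0}\dd t$ is even, vanishes to order $k$, and solves $X_0\varphi'=E$. Then $X'(\eps^i\varphi')-\eps^iE$ consists of terms of weight at least $3i+k+2$, all divisible by $\eps^{i+1}$.

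(b) If $\overline E=E$ and $i\ge2$, let $\varphi''$ be given by Lemma~\ref{l:homol}. Then
\[ X'(\eps^{i-1}\varphi'')-\eps^iE=\eps^i(Z-Z_0)\varphi''+\sum_{j\ge2}\eps^{i-1+j}X_j'\varphi''+\eps^i(X_1'-Z)\varphi''. \]
The first two terms have weight at least $3i+k+1$. The last one has weight at least $3i+k-1$, and its average is $(\overline{X_1'}-Z)\varphi''=0$. Operation (a) replaces it by terms of weight at least $3i+k+1$.

We first apply (a) to $\eps F_1$, after which all the remaining terms are divisible by $\eps^2$. We then write each of them as $E=\overline E+(E-\overline E)$ and apply (b) and (a). This raises the minimal weight by at least one and preserves the divisibility by $\eps^2$. We stop after $4R$ rounds. Each round costs a number of derivatives depending only on $\nu_0$ and $\tau$.
\end{proof}

\subsection{The bootstrap}
We now prove Theorems~\ref{th:bound} and~\ref{th:conv}, writing $m_0$ for the Sobolev index in their statements. By reversibility we only treat $t\ge0$. We choose the parameters in the following order:
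\begin{itemize}
\item $R=2r+4$, then $\nu_0$ from Lemma~\ref{l:exp}, $\nu$ from Proposition~\ref{p:cohom}, and $\nu'=\nu+\nu_0$;
\item $a=1/(8\nu')$, $\Lambda=h^{-a}$, and $n$ such that $a(n-7-\nu')\ge R$;
\item $s_1$ from Proposition~\ref{p:tail}, $s=2s_1+m_0+10$, and $m=4rs/a$, so that $\Lambda^m=\lambda_*^s$.
\end{itemize}
Let $w_\flat=P_{\le\Lambda}w$. Suppose that the solution exists in $C([0,T];H^s)$, with $T\le h^{-r}$, and satisfies there
\begin{equation}\label{boot}
d_m(w_\flat)\le h^{1/2},\qquad\Theta(\Lambda)\le\Lambda^{-m},\qquad\|P_{>\Lambda}w\|_{H^s}\le1,\qquad\|\vartheta\|_{C^{s_1}}\le A.
\end{equation}
This holds for small $T$ by Lemma~\ref{l:lwp}. We shall improve the four bounds. The large constant $A$ is fixed at the end. The constants $C$ below do not depend on it, provided $h\le h_0(A)$.

\subsection{The truncation error}
By \eqref{boot}, $\Theta(\Lambda/\log^4\Lambda)\le C\Lambda^{6-m}$ and $\Theta(\lambda/\log^4\lambda)\le C\lambda^{6-s}$. Proposition~\ref{p:tail} with $M=m+n$ gives
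\[ \Theta(\Lambda)\le\Lambda^{7-n-m},\qquad\Theta(\lambda)\le\lambda^{7-n-s}\quad(\lambda\ge\lambda_*). \]
As $\Theta$ is nonincreasing and $\Lambda^m=\lambda_*^s$, we get $\Theta(\lambda)\le\Lambda^{7-n}\lambda^{-s}$ for all $\lambda\ge\Lambda$. Hence
\begin{equation}\label{gain}
\Lambda^{m+\nu'}\Theta(\Lambda)\le h^R,\qquad\|P_{>\Lambda}w\|_{H^{s+4}}\le Ch^R,
\end{equation}
which improves the second and third bounds in \eqref{boot}.

Let $p_0$ be the degree of the polynomial $X^\eps$, and set $\bar w=P_{\le p_0\Lambda}w$. By \eqref{gain}, $\bar w-w_\flat=O(h^R)$ in $H^{m+\nu'}$. Since $\cT$ is bounded in every Sobolev space,
\[ d_{m+\nu'}(\bar w)\le C\Lambda^{\nu'}h^{1/2}+Ch^R\le h^{1/4}. \]
In particular $w_\flat$ and $\bar w$ are bounded in $H^{m+\nu'}$. In the identity $\partial_t\bar w=P_{\le p_0\Lambda}\cX(w)$ we replace $w$ by $w_\flat$, using \eqref{regular} and \eqref{gain}. We then replace $\cX$ by $X^\eps$, using Lemma~\ref{l:exp}. The projection acts trivially on $X^\eps(w_\flat)$, so that
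\begin{equation}\label{approx}
\|\partial_t\bar w-X^\eps(\bar w)\|_{H^{m+\nu}}\le Ch^R,\qquad\text{and likewise}\qquad\|V(w)-V^\eps(\bar w)\|_{C^1}\le Ch^R.
\end{equation}

\subsection{The actions}
Let $\mathcal I(w)=(n^{2m+1}I_n(u),n^{2m+1}I_n(v))_{n\ge1}$. This is an even element of $\cA_m$ with values in $\ell^1$, and $X_0\mathcal I=Z\mathcal I=0$. We apply Proposition~\ref{p:cohom} to $X'=X^\eps$ and $F=-X^\eps\mathcal I$, for which $\overline{F_1}=-Z\mathcal I=0$. By \eqref{approx}, the modified energy $\mathcal E=\mathcal I+\varphi$ satisfies $\frac{\dd}{\dd t}\mathcal E(\bar w)=O(h^R)$. Since $\varphi=O(h^2)$ and $Th^R\le h^2$,
\begin{equation}\label{actions}
\|\mathcal I(\bar w(t))-\mathcal I(w_0)\|_{\ell^1}\le Ch^2.
\end{equation}
We compare $\bar w$ with a point of $\cT$ having the same angles, and use $|\sqrt I-\sqrt{I'}|^2\le|I-I'|$. As the inverse of the Birkhoff map is Lipschitz near the image of $\cT$, we obtain
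\begin{equation}\label{dist}
d_m(\bar w)+d_m(w_\flat)\le Ch,
\end{equation}
which improves the first bound in \eqref{boot}.

\subsection{The stretching of the surface}
We follow the solution in the frame of a surface particle. To this end we apply Proposition~\ref{p:cohom}, with Sobolev index $1$, to
\[ X'(w)=X^\eps(w)+\eps\,V^\eps(w)|_{x=0}\;w_x,\qquad F(w)=\eps\,\partial_xV^\eps(w)|_{x=0}. \]
The field $X'$ is reversible and $F$ is odd. As $V_0=-\frac23(u-v)$, where $u$ and $v$ have zero mean, we have $\overline{X_1'}=Z$ and $\overline{F_1}=0$. Let $\varphi$ be the resulting function and $\Psi(t,x)=\varphi(\bar w(t,\cdot+x))$. Then $\|\Psi\|_{C^{2s_1+1}}\le C\eps$. Since $\cT$ is invariant under translations, \eqref{approx} gives
\[ (\partial_t+\eps V\partial_x)\Psi=\eps V_x+e,\qquad\|e\|_{C^0}\le Ch^R. \]
The other terms of this identity are bounded in $C^{2s_1}$, so $\|e\|_{C^{s_1}}\le Ch^{r+2}$ by interpolation. From $\partial_t\log\chi_\alpha=\eps V_x\circ\chi$ we infer
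\[ \log\chi_\alpha(t,\alpha)=\Psi(t,\chi(t,\alpha))-\Psi(0,\alpha)-\int_0^te(t',\chi(t',\alpha))\,\dd t'. \]
As $\|\chi_\alpha-1\|_{C^{s_1}}\le A\eps\le\frac12$, the right-hand side is at most $C\eps$ in $C^{s_1}$. Thus $\|\vartheta\|_{C^{s_1}}\le C$, which improves the last bound in \eqref{boot} if $A$ is large enough.

\subsection{Proof of Theorems~\ref{th:bound} and~\ref{th:conv}}
By \eqref{gain} and \eqref{dist}, $w$ is bounded in $H^{s+4}$ as long as \eqref{boot} holds, and then $1+\eps\zeta\ge\frac12$ and $\mathfrak a\ge\frac12$. Lemma~\ref{l:lwp} and a continuity argument show that the solution exists and satisfies \eqref{boot} up to $T=h^{-r}$. Iterating \eqref{tail} for $\lambda\ge\lambda_*$ shows that $\Theta$ decays faster than any power, so the solution is smooth. Since $m_0\le s$, the stated estimates follow from \eqref{gain}, \eqref{actions} and \eqref{dist}.\qed

\section{Nonresonance of random profiles}\label{s:generic}

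It remains to prove Theorem~\ref{th:generic}. We need a quantitative form of the nondegeneracy of the KdV frequencies, which is due to Krichever and to Bikbaev and Kuksin \cite{BK} for finite-gap potentials. We obtain it from the isoperiodic deformations of Grinevich and Schmidt \cite{GS}. We use the notations of Appendix~\ref{s:appKdV}, and the constants may now depend on $q$.

\subsection{The Hessian of the KdV Hamiltonian}
We define vectors $M_j=(M_{nj})_{n\ge1}$ by
\[ M_{nj}=\frac2\pi\int_{\mathfrak g_n}\frac{\kappa(\lambda)\,\dd\lambda}{(\lambda-\mu_j)^2}\quad(n\ne j),\qquad\sum_n\pi nM_{nj}=-1. \]
Then
\begin{equation}\label{Mbound}
0\le M_{nj}\le CI_n(n^2-j^2)^{-2}\qquad(n\ne j).
\end{equation}
Up to a sign, $\pi M_{nj}$ is also the integral of $\Delta'/((\lambda-\mu_j)\sqrt{\Delta^2-4})$ around $\mathfrak g_n$. It is thus $O(n^{-1}|n^2-j^2|^{-1})$, locally uniformly on a complex neighborhood of $H^1$. So the maps $q\mapsto jM_j\in\ell^1$ are holomorphic there, and locally bounded uniformly in $j$.

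\begin{lemma}\label{l:diag}
For $i\ne j$ we have $\dd^2H^*[M_i,M_j]=0$.
\end{lemma}
\begin{proof}
By continuity we may assume that exactly the first $g\ge\max(i,j)$ gaps are open, and we take $(I_1,\dots,I_g)$ as variables. Write $\Delta=2\cos p$. Then $p'=\prod_{n\le g}(\lambda-\mu_n)/(2\sqrt{\mathsf P})$, where $\mathsf P$ is the monic polynomial whose roots are the $2g+1$ edges of the spectrum. At infinity,
\begin{equation}\label{pexp}
p=\sqrt\lambda-\tfrac14H_0\lambda^{-3/2}-\tfrac1{16}H\lambda^{-5/2}+O(\lambda^{-7/2}).
\end{equation}
For a tangent vector $D$, the function $D\Delta$ vanishes at the closed gaps. Hence $\sqrt{\mathsf P}\,Dp$ is entire, and by \eqref{pexp} it is a polynomial of degree less than $g$. It determines $D$, since the $I_n$ are constant multiples of the integrals of $p\,\dd\lambda$ around the gaps. So every such polynomial occurs, and there are vector fields $D_j$ with
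\[ D_jp=f_jp',\qquad f_j=(\lambda-\mu_j)^{-1}. \]
An integration by parts gives $D_jI_n=M_{nj}$ for $n\ne j$, and \eqref{pexp} gives $D_jH_0=-2$. Thus $D_jI=M_j$.

Differentiating $p'(\mu_j)=0$, we find $D_i\mu_j=(\mu_i-\mu_j)^{-1}$, and then
\[ D_iD_jp=(\mu_i-\mu_j)^{-2}(D_ip-D_jp)+(f_if_jp')'. \]
The last term has zero integral around each gap and is $O(\lambda^{-7/2})$. Therefore $D_iD_j-(\mu_i-\mu_j)^{-2}(D_i-D_j)$ annihilates $H$ and every $I_n$. The chain rule concludes the proof.
\end{proof}

\begin{lemma}\label{l:nu}
Let $\mathsf h_j=\dd^2H^*[M_j,M_j]$. For $q$ given by \eqref{gauss}, there are almost surely $c,L>0$ such that $|\mathsf h_j|\ge cj^{-L}$ for all $j$.
\end{lemma}
\begin{proof}
The functions $\pi^2j^2\mathsf h_j$ are holomorphic, locally bounded uniformly in $j$, and equal to $-6$ at $q=0$. So almost surely there is $n_0$ such that they all have modulus at least $3$ at $P_{>n_0}q$. Fix $n_0$, and condition on such a tail and on the direction of $(g_n,g'_n)_{n\le n_0}$. The length $t$ of this vector has a density. By Cartan's lemma, on each interval $[0,t_0]$ the set where $j^2|\mathsf h_j|\le\beta$ has measure at most $C\beta^c$, uniformly in $j$. We conclude by the Borel--Cantelli lemma.
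\end{proof}

\subsection{Gradient of the small divisors}

\begin{lemma}\label{l:grad}
Let $q\in\cH$ satisfy the conclusion of Lemma~\ref{l:nu}, and $I_n\ge ce^{-Cn}$ for all $n$. Then
\[ \|\dd(l\cdot\omega)(q)\|_{\cH^*}\ge c\,W(l)^{-36}\qquad\text{for all }l\ne0. \]
\end{lemma}
\begin{proof}
Write $W=W(l)$ and $A_{nj}=-\pi nM_{nj}$. The diagonal entries of $A$ are bounded, and each exceeds by $1$ the sum of the moduli of the other entries in its column. So $A$ is invertible on $\ell^1$, and
\[ l=\sum_jc_jM_j,\qquad c\le\|(c_j)\|_{\ell^1}\le CW. \]
By Lemma~\ref{l:diag}, the derivative of $l\cdot\omega$ in the direction $M_j$ is $c_j\mathsf h_j$. By \eqref{Mbound}, $|I_jM_{nj}|\le CI_n$. Thus $I_jM_j$ is the variation of the actions along a tangent vector of bounded norm in $\cH$, obtained by dilating each pair of Birkhoff coordinates. It is therefore enough to bound from below
\[ \beta:=\sup_jj^{-L}I_j|c_j|. \]

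Let $S$ be the support of $l$ and $k=|S|$. For $n\notin S$ we have $\sum_jA_{nj}c_j=0$, so $|c_n|\le CI_nW$ by \eqref{Mbound}. Hence
\[ \eta:=\sum_{n\notin S}|c_n|\le\sum_n(\beta n^L/I_n)^{1/4}(CI_nW)^{3/4}\le C\beta^{1/4}W. \]
The same relation gives $|\sum_{j\in S}A_{nj}c_j|\le C\eta$. Write
\[ \phi(\lambda)=\sum_{j\in S}\frac{c_j}{(\lambda-\mu_j)^2}=\frac{P(\lambda)}{\prod_{i\in S}(\lambda-\mu_i)^2},\qquad\deg P\le2k-2. \]
By the mean value theorem, for each $n\notin S$ there is $\xi_n\in\mathfrak g_n$ with $|\phi(\xi_n)|\le C\eta/I_n$. We select $2k-1$ such indices with $n\le3k$. The points $\xi_n$ are uniformly separated, and $|P(\xi_n)|\le C^k\eta\prod_{i\in S}(ki)^4$. Lagrange interpolation gives, for $j\in S$,
\[ |c_j|\prod_{i\in S\setminus\{j\}}(\mu_j-\mu_i)^2=|P(\mu_j)|\le C^k(kj)^{4k-4}\,\eta\prod_{i\in S}(ki)^4. \]
Since $|\mu_j-\mu_i|\ge c|j^2-i^2|\ge cj^2/(2i)$, we obtain
\[ \sum_{j\in S}|c_j|\le C^kk^{8k}\,\eta\prod_{i\in S}i^6\le CW^8\eta, \]
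where we used $(k!)^2\le\prod_{i\in S}i^2\le W$. Thus $c\le CW^9\beta^{1/4}$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:generic}}
The series \eqref{gauss} lies almost surely in $\cH$, so it is smooth. We use the following elementary fact.

\begin{lemma}\label{l:proba}
Let $(f_\iota)$ be a countable family of real $C^2$ functions on $H^1$, and let $W_\iota\ge1$ with $\sum W_\iota^{-1}<\infty$. Assume that $\|\dd f_\iota\|+\|\dd^2f_\iota\|\le CW_\iota$ locally uniformly. Then almost surely
\[ \inf_\iota W_\iota^{\tau_0}\|\dd f_\iota(q)\|_{\cH^*}>0\quad\Longrightarrow\quad\inf_\iota W_\iota^{2\tau_0+7}|f_\iota(q)|>0. \]
\end{lemma}
\begin{proof}
By separability we may restrict $q$ to a ball of $H^1$ on which the bounds are uniform. We drop the index $\iota$. The norm $\|\dd f\|_{\cH^*}^2$ is comparable to $\sum n^2(|\partial_{g_n}f|^2+|\partial_{g_n'}f|^2)$, and these derivatives are $O(We^{-\sqrt n})$. Under the assumption, for all but finitely many $\iota$, one of those with $n\le W$ has modulus at least $\eta=W^{-\tau_0-2}$.

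Fix the other Gaussian variables, and cut the remaining line into intervals of length $c\eta/W$. On an interval containing a point where $|f'|\ge\eta$, we have $|f'|\ge\eta/2$. The set $\{|f|\le W^{-2\tau_0-7}\}$ then occupies a proportion at most $CW^{-2}$ of it. Summing over the $2W$ possible variables gives a probability $O(W^{-1})$, and the Borel--Cantelli lemma applies. The finitely many remaining indices are harmless, since $\{f=0,\ \dd f\ne0\}$ is a null set.
\end{proof}

We first take for $f_n$ the Birkhoff coordinate $x_n$, with $W_n=e^n$ and $\tau_0=1$. Lemma~\ref{l:birk} gives $\|\dd x_n\|_{\cH^*}\ge cn^{-1/2}e^{-\sqrt n}$, so almost surely $I_n\ge ce^{-18n}$. By Lemma~\ref{l:nu}, the assumptions of Lemma~\ref{l:grad} therefore hold almost surely. We then fix $v_0$ and apply Lemma~\ref{l:proba} to the functions $l\cdot\omega(\cdot)+l'\cdot\omega(v_0)$ with $l\ne0$, with weights $W(l)W(l')$ and $\tau_0=36$. Exchanging the roles of $u_0$ and $v_0$, we obtain \eqref{dioph} with $\tau=79$.\qed

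\appendix
\section{Useful results}\label{s:app}

\subsection{Water waves}
We only need the local Cauchy theory at fixed $h$, and with a loss of derivatives. It is contained in \cite{ABZ}, whose uniformly local spaces include periodic functions.

\begin{lemma}\label{l:lwp}
Let $h>0$ and $s\ge10$. A datum $w(0)\in H^{s+4}$ with $1+\eps\zeta\ge\frac12$ and $\mathfrak a\ge\frac12$ generates a unique solution of \eqref{WW} in $C([0,T_0];H^s)$, where $T_0>0$ depends only on $h$, $s$ and $\|w(0)\|_{H^{s+4}}$.
\end{lemma}

The next identity is a consequence of the shape derivative formula $\dd G[\dot\zeta]\psi=-\eps^2G(B\dot\zeta)-\eps(V\dot\zeta)_x$, see \cite{La05,La13}.

\begin{lemma}\label{l:lannes}
In the unknowns $\eta=\dot\zeta$ and $\phi=\dot\psi-\eps^2B\dot\zeta$, the linearization of \eqref{WW} at a solution is
\begin{equation}\label{linearized}
\partial_t\eta+\eps(V\eta)_x=G(\zeta)\phi,\qquad\partial_t\phi+\eps V\phi_x+\mathfrak a\eta=0.
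\end{equation}
\end{lemma}

\subsection{The periodic KdV equation}\label{s:appKdV}
We refer to \cite{KP03} for the following facts and for \eqref{pexp}. For a real potential $q$ of zero mean, let $\Delta(\lambda)$ be the discriminant of $-\partial_x^2+q$. It is unchanged by translations and by the reflection of $q$. Let $\mathfrak g_n$ be the closure of the $n$-th gap, possibly a point, and let $\mu_n\in\mathfrak g_n$ be the corresponding zero of $\Delta'$, which is simple. We have $\mathfrak g_n\subset[-Cn^2,Cn^2]$ and $\operatorname{dist}(\mathfrak g_n,\mathfrak g_j)\ge c|n^2-j^2|$. The actions are
\[ I_n=\frac2\pi\int_{\mathfrak g_n}\kappa(\lambda)\,\dd\lambda,\qquad\kappa=\operatorname{arccosh}(|\Delta|/2). \]
Locally uniformly on a complex neighborhood of $H^1$, the $\mu_n$ are holomorphic, and the gaps are enclosed in disjoint contours of bounded length on which $\Delta'/\sqrt{\Delta^2-4}=O(1/n)$. Finally, let $\cH$ be the space of zero-mean functions with $\sum_ne^{2\sqrt{|n|}}|\hat q_n|^2<\infty$.

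\begin{lemma}\label{l:birk}
\textup{(i)} \cite{KP03,KP09} There is a canonical map $q\mapsto(x_n,y_n)_{n\ge1}$ such that $I_n=\frac12(x_n^2+y_n^2)$. For every $m\in\N$ it is a bi-analytic diffeomorphism from $H^m$ onto $\{\sum n^{2m+1}I_n<\infty\}$. It is also a diffeomorphism from $\cH$ onto $\{\sum ne^{2\sqrt n}I_n<\infty\}$. We have $H_0:=\frac12\int q^2=\sum2\pi nI_n$, and the Hamiltonian $H=\int\frac12q_x^2+q^3$ depends only on the actions. The frequencies are $\omega_n=\partial H/\partial I_n$.

\textup{(ii)} \cite{KMMT} The function $H^*=H-\sum(2\pi n)^3I_n$ extends analytically to a complex neighborhood of the positive cone of $\ell^2$, and $\dd^2H^*(0)=-6\,\mathrm{Id}$.
\end{lemma}

\end{document}
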